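\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\frs}{\mathfrak{s}}
\newcommand{\CF}{\mathit{CF}}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\HFh}{\widehat{\mathit{HF}}}
\newcommand{\xs}{\mathbf{x}}
\newcommand{\ys}{\mathbf{y}}
\newcommand{\as}{\boldsymbol{\alpha}}
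\newcommand{\bs}{\boldsymbol{\beta}}
\newcommand{\gs}{\boldsymbol{\gamma}}
\newcommand{\Th}{\Theta^3_{\Z}}
\newcommand{\Uh}{\widehat{\Upsilon}}
\renewcommand{\d}{\partial}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cost}{cost}

\title{A torsion summand of the homology cobordism group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the three-dimensional homology cobordism group has a direct summand isomorphic to $(\Z/2)^\infty$. The summand is split off by new homomorphisms with values in $\bF_p^\times$, which compare Heegaard Floer homology in characteristic $p$ with Heegaard Floer homology in characteristic zero. We evaluate them using a lattice model for surgeries on highly twisted links.
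\end{abstract}

\maketitle

\section{Introduction}

Oriented integer homology 3-spheres, taken up to smooth homology cobordism, form an abelian group $\Th$ under connected sum. Furuta \cite{Furuta} showed that this group contains $\Z^\infty$. Fr\o yshov \cite{Froyshov} split off a copy of $\Z$, and Dai, Hom, Stoffregen and Truong \cite{DHST} split off a copy of $\Z^\infty$. The torsion subgroup has been much less accessible. See \cite{ManolescuICM} for a survey.

An element of order two generates a direct summand exactly when it is not divisible by two. To exhibit such an element, one needs a homomorphism to a finite group which does not vanish on it. Reductions of integer valued homomorphisms vanish on all torsion. The Rokhlin homomorphism vanishes on elements of order two, by the theorem of Manolescu \cite{ManolescuPin} which disproved the triangulation conjecture.

In this paper, we construct homomorphisms of the required kind, together with homology spheres which they detect. We prove the following:

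\begin{thm}\label{thm:main}
The group $\Th$ has a direct summand isomorphic to $(\Z/2)^\infty$.
\end{thm}

Combining this with \cite{DHST}, we obtain
\[
\Th\cong \Z^\infty\oplus(\Z/2)^\infty\oplus A
\]
for some abelian group $A$.

\subsection{Homomorphisms to $\bF_p^\times$}

Theorem~\ref{thm:main} follows from a more precise statement.

\begin{thm}\label{thm:kappa}
\leavevmode
\begin{enumerate}
\item For each prime $p$, Heegaard Floer homology determines a subgroup $\Theta_p\subset \Th$ with torsion-free quotient, and a homomorphism
\[
\kappa_p\colon \Theta_p\to \bF_p^\times.
\]
In particular, $\kappa_p$ is defined on every element of finite order.
\item For each odd prime $p$, there is a homology sphere $Y_p$ with an orientation reversing self-diffeomorphism, such that $\kappa_p(Y_p)=-1$, and $\kappa_q(Y_p)=1$ for all primes $q\neq p$.
\end{enumerate}
\end{thm}

The summand is generated by the $Y_p$ with $p\equiv 3\pmod 4$, these being the primes for which $-1$ is not a square. Each $Y_p$ is surgery on a four component link. No non-zero element of the summand bounds a definite 4-manifold or a rational homology ball; see Remark~\ref{rem:definite}.

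\subsection{History and overview of the proof}

If $Y\cong -Y$, then $Y\#Y$ bounds a homology ball, so candidates for 2-torsion are plentiful. Boyle and Chen \cite{BoyleChen} proposed branched double covers of certain amphichiral knots. Hendricks, Stoffregen and Zemke \cite{HSZ} studied splices of knots with their mirrors, and found that their involutive Floer complexes are locally trivial.

Over a field, the only homology cobordism invariant carried by the complex $\CF^-(Y)$ is the correction term of Ozsv\'ath and Szab\'o \cite{OSAbs}, and this vanishes on torsion. Over $\Z$ there is more information. (For related phenomena in symplectic topology, see Kawamoto and Shelukhin \cite{KS}.) Suppose that $Y$ has finite order. We show that there is a class in $\HFh_0(Y;\Z_{(p)})$ which comes from the top of the $U$-tower both over $\bF_p$ and over $\Q$. Each of the two towers is normalized by a generator of $\HF^\infty(Y;\Z)$, and $\kappa_p(Y)$ is the ratio of the two normalizations. The existence of this class rests on a dichotomy which is modeled on the total orders of Hom \cite{Hom} and of Dai, Hom, Stoffregen and Truong \cite{DHST} \cite{DHSTConc}.

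Our computation of $\kappa_p$ is guided by lattice homology. For the boundary of a plumbing tree, N\'emethi \cite{Nemethi} defined a complex from the superlevel sets of a weight function on a Euclidean space. Zemke \cite{Zemke} proved that it computes Heegaard Floer homology with $\bF_2$ coefficients, and asked for extensions beyond trees. Our manifolds are not presented as plumbings, and we need odd characteristic, so we construct directly the part of such a theory that we require.

We consider surgeries $Y_N$ on links obtained from a fixed link by inserting multiples of $N$ full twists. The weight function is
\[
F(t)=N\,G(t)+\Lambda(t),\qquad t\in \R^4,
\]
where $\Lambda$ is quadratic and $G$ is an explicit periodic function determined by the twisting. We show in Theorem~\ref{thm:lattice} that 2-cycles on which $G$ is positive give Floer cycles for $Y_N$, with any coefficients. There are two steps:
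\begin{enumerate}
\item \emph{Estimates which are uniform in $N$}. To each $t$ we assign a probability measure on a set of basepoints, and hence a filtered complex. Up to an error independent of $N$, this complex has one generator, at level $F(t)$. The error vanishes at the lattice points which matter, and this is what makes an exact computation of $\kappa_p$ possible.
\item \emph{Non-vanishing}. The trace of the surgery has $b_2^+=2$, so its cobordism maps vanish on $\HF^\infty$. We show that a two parameter family of chains nevertheless maps to a generator.
\end{enumerate}

Weighted basepoints come from the Upsilon invariant of Ozsv\'ath, Stipsicz and Szab\'o \cite{OSS}, and from its extension to graphs by Alishahi \cite{Alishahi}. The error in the first step includes a boundary depth in the sense of Usher \cite{Usher}; compare \cite{AllenLivingston}. Its boundedness is analogous to the bridge number bound of Juh\'asz, Miller and Zemke \cite{JMZ}. The effect of twisting on Upsilon was studied by Feller and Hubbard \cite{FellerHubbard} for braids, and by Ballinger and Dunkerley \cite{BD} for graphs. The second step adapts the proof of the large surgery formula \cite{OSKnots}.

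Finally, $G$ can be prescribed almost arbitrarily. Amphichirality of $Y_N$ corresponds to the identity $G(it)=-G(t)$ on $\bC^2=\R^4$. The problem is thereby reduced to separating certain 2-cycles in a 4-torus from their rotations by $i$. We do this using the mechanism behind Pontryagin's surfaces \cite{Pontryagin}: an intersection point of a rational cycle with a mod $p$ cycle can be removed locally.

\subsection{Further questions}

\begin{question}
Does $\kappa_p$ take a value other than $\pm1$ on an element of finite order?
\end{question}

\begin{rem}
Such an element would have order greater than two. We know of no construction of homology cobordisms which would produce one.
\end{rem}

\begin{question}
Is there a plumbed homology sphere of order two in $\Th$?
\end{question}

\section{Background}

\subsection{Heegaard Floer homology over $\Z$}

A homology sphere will always mean an oriented integer homology 3-sphere. We use the original theory of Ozsv\'ath and Szab\'o \cite{OSDisks} with integer coefficients; see also \cite{AM} for signs. No naturality statements are needed. Gradings are normalized so that $\HF^-(S^3)=\Z[U]$ is generated in degree $0$. We use the following facts about homology spheres.
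\begin{enumerate}[label=(F-\arabic*),ref=F-\arabic*]
\item\label{F1} $\CF^-(Y)$ is a finitely generated, free, $\Z$-graded complex over $\Z[U]$. The group $\HF^\infty(Y)\cong\Z[U,U^{-1}]$ is supported in even degrees \cite{OSProperties} \cite{OSTriangles}.
\item\label{F2} $\CF^-(-Y)$ is homotopy equivalent to the $\Z[U]$-dual of $\CF^-(Y)$, and $\CF^-(Y\#Y')\simeq \CF^-(Y)\otimes_{\Z[U]}\CF^-(Y')$ \cite{OSProperties} \cite{OSAbs}.
\item\label{F3} Let $W$ be a negative definite cobordism from $Y$ to $Y'$ with $b_1(W)=0$, and let $\frs\in \Spin^c(W)$. The cobordism map is induced by a $\Z[U]$-equivariant chain map of degree $(c_1(\frs)^2+b_2(W))/4$, and it is an isomorphism on $\HF^\infty$ \cite[Section~9]{OSAbs}.
\end{enumerate}
Over a field $\bF$, the complex $\CF^-(Y;\bF)$ is homotopy equivalent to a direct sum of two-step complexes $\d x=U^ny$, with $n\ge 1$, and one copy of $\bF[U]$. We write $d_{\bF}(Y)$ for the degree of the generator of the last summand. This defines a homomorphism $\Th\to \Z$.

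\subsection{Weighted basepoints}

Let $(\Sigma,\as,\bs)$ be a Heegaard diagram of genus $g\ge 3$ for a homology sphere. Let $C(\as,\bs)$ be the complex obtained from $\CF^-$ by setting $U=1$. It is freely generated over $\Z$ by $\bT_\alpha\cap \bT_\beta$, it is $\Z/2$-graded, and it does not depend on the basepoint. Its homology is $\Z$, in even parity. A \emph{generating cycle} is a cycle which represents a generator.

Each point $z\in \Sigma\setminus(\as\cup\bs)$ determines an absolute grading $\gr_z$ on the generators. We choose almost complex structures so that holomorphic curves have non-negative multiplicity in every region. A \emph{weight} is a finitely supported probability measure $\nu$ on $\Sigma\setminus(\as\cup \bs)$. We put
\[
\gr_\nu(\xs)=\int \gr_z(\xs)\,d\nu(z).
\]
Here and below, a function on generators is extended to chains by taking the minimum over the generators which appear. It takes the value $+\infty$ on the zero chain. Thus $\gr_\nu(\d c)\ge \gr_\nu(c)-1$. An even cycle $c$ with $\gr_z(c)\ge 0$ is the same thing as a degree zero cycle in $\CF^-(\as,\bs,z)$.

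We write $\Upsilon(\as,\bs,\nu)$ for the maximum of $\gr_\nu$ over generating cycles. The \emph{depth} $\dep(\as,\bs,\nu)$ is the least $\delta\ge 0$ such that every boundary $c$ can be written as $\d c'$ with
\[
\gr_\nu(c')\ge \gr_\nu(c)+1-\delta.
\]

\begin{lem}\label{lem:basic}
\leavevmode
\begin{enumerate}
\item $\Upsilon$ and $\dep$ are unchanged by isotopies and handleslides which miss the support of $\nu$.
\item If the diagram represents $S^3$ and $\nu$ is a point mass, then $\Upsilon=\dep=0$.
\item Suppose that $|\gr_{\nu'}(\xs)-\gr_\nu(\xs)-a|\le \epsilon$ for all generators $\xs$. Then replacing $\nu$ by $\nu'$ changes $\Upsilon$ by $a$, up to an error of at most $\epsilon$, and changes $\dep$ by at most $2\epsilon$.
\end{enumerate}
\end{lem}
\begin{proof}
As in the proof of invariance of knot Floer homology \cite{OSKnots}, the homotopy equivalences associated to these moves in \cite{OSDisks} serve for all basepoints $z$ in the support at once. Hence the maps do not decrease any $\gr_z$, and the homotopies increase each $\gr_z$ by at least one. This gives the first claim. The second holds because $\HF^-(S^3)=\Z[U]$, and the third is immediate.
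\end{proof}

\subsection{Triangles}

Consider a Heegaard triple $(\Sigma,\as,\bs,\gs)$ for a 2-handle cobordism $W$ between rational homology spheres. If $(\Sigma,\bs,\gs)$ is a standard diagram for a connected sum of copies of $S^1\times S^2$, let $\theta$ be its top generator and put $\gr_z(\theta)=0$. If it represents $S^3$, let $\theta$ be any generator. For $\psi\in \pi_2(\xs,\theta,\ys)$, we have
\begin{equation}\label{eq:grading}
\begin{split}
&\gr_z(\ys)-\gr_z(\xs)-\gr_z(\theta)\\
&\qquad=2n_z(\psi)-\mu(\psi)+\frac{c_1(\frs_z(\psi))^2-2\chi(W)-3\sigma(W)}{4}.
\end{split}
\end{equation}
For standard triples this is \cite[Section~7]{OSTriangles}. The general case follows by moving $\bs$ into standard position through isotopies and handleslides which miss $z$.

If $\cP$ is a triply periodic domain, then by \cite[Section~6]{OSTriangles},
\begin{equation}\label{eq:chern}
\langle c_1(\frs_z(\psi)),[\cP]\rangle=\widehat\chi(\cP)+\#\d\cP-2n_z(\cP)+2\sigma(\psi,\cP).
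\end{equation}
Here $\widehat\chi$ is the Euler measure. The dual spider number $\sigma(\psi,\cP)$ is the total multiplicity of $\cP$ at the image of an interior point of the triangle, corrected by three intersection numbers. These pair an arc from the interior point to an edge of the triangle with the corresponding part of $\d\cP$. Note that only the term $n_z(\cP)$ depends on $z$.

\section{The homomorphisms $\kappa_p$}\label{sec:kappa}

In this section, we prove the first part of Theorem~\ref{thm:kappa}. Fix a prime $p$.

\subsection{Periods}

Let $Y$ be a homology sphere, and pick a generator of $\HF^\infty_0(Y;\Z)$. For a field $\bF$, there are natural maps
\[
e\colon \HF^-_0(Y;\bF)\to \HF_0^\infty(Y;\bF)=\bF\quad\text{and}\quad \pi\colon \HF^-_0(Y;\bF)\to \HFh_0(Y;\bF).
\]

\begin{define}
Classes $x'\in \HF^-_0(Y;\bF_p)$ and $x''\in \HF^-_0(Y;\Q)$ are \emph{matched} if $\pi(x')$ and $\pi(x'')$ are the images of a single class in $\HFh_0(Y;\Z_{(p)})$. The \emph{period module} of $Y$ is
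\[
\Pi_p(Y)=\{(e(x'),e(x'')): x',x''\text{ are matched}\}\subset \bF_p\times \Q.
\]
\end{define}

This is a $\Z_{(p)}$-submodule of the ring $\bF_p\times\Q$, so it does not depend on the generator which we picked. It has the following properties:
\begin{enumerate}
\item $\Pi_p(S^3)$ is the diagonal copy of $\Z_{(p)}$.
\item $\Pi_p(Y)\cdot \Pi_p(Y')\subset \Pi_p(Y\#Y')$.
\item $\Pi_p(Y)$ depends only on the class of $Y$ in $\Th$.
\end{enumerate}
The first is clear. The second follows from \eqref{F2}, since tensor products of matched classes are matched. For the third, the chain map in \eqref{F3} takes matched classes to matched classes, and preserves $e$ up to an overall sign. We apply this to a homology cobordism and to its reverse.

Let $\Theta_p$ be the set of $Y$ such that $\Pi_p(Y)$ and $\Pi_p(-Y)$ both contain a unit of $\bF_p\times \Q$. It is a subgroup of $\Th$. If $u\in \Pi_p(Y)$ and $u'\in \Pi_p(-Y)$ are units, then $u'\cdot\Pi_p(Y)\subset \Z_{(p)}$ and $uu'\in \Z_{(p)}^\times$. Therefore
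\begin{equation}\label{eq:rank-one}
\Pi_p(Y)=\Z_{(p)}\cdot u.
\end{equation}

\begin{define}
For $Y\in \Theta_p$, the module $\Pi_p(Y)$ has a unique generator of the form $(\kappa,p^n)$, with $\kappa\in \bF_p^\times$ and $n\in \Z$. We set $\kappa_p(Y)=\kappa$.
\end{define}

By the second property above and \eqref{eq:rank-one}, $\kappa_p$ is a homomorphism.

\begin{example}
The same definition applies to abstract complexes. Consider generators $a,b,x_0,x_1,x_2$ of degrees $1,-1,0,-2,2$, with
\begin{gather*}
\d b=2pUx_0+p^2x_1+U^2x_2,\\
\d x_0=-pUa,\qquad \d x_1=U^2a,\qquad \d x_2=p^2a.
\end{gather*}
After inverting $U$, the homology is generated by $x_0+pU^{-1}x_1$. The cycles $x'=x_0$ and $x''=x_0+p^{-1}Ux_2$ are matched, with periods $(1,-1)$.
\end{example}

\subsection{Elements of finite order}

\begin{lem}\label{lem:dichotomy}
Suppose that $d_{\bF_p}(Y)=d_\Q(Y)=0$. Then $\Pi_p(Y)$ contains a unit, or else $(1,0)\in \Pi_p(-Y)$.
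\end{lem}
\begin{proof}
Pick $x''\in \HF_0^-(Y;\Q)$ with $e(x'')\ne 0$. After rescaling, $\pi(x'')$ is $p$ times an integral class, so $x''$ is matched with $0$. Hence $\Pi_p(Y)$ contains a non-zero element of $0\times \Q$. If $\Pi_p(Y)$ contains no unit, it follows that
\begin{equation}\label{eq:no-unit}
\Pi_p(Y)\subset 0\times \Q.
\end{equation}
We assume this from now on.

For a field $\bF$, the spaces $\HFh_0(Y;\bF)$ and $\HFh_0(-Y;\bF)$ are dual. Let $I_\bF$ be the image of $\pi$ in the former. Decomposing $\CF^-(Y;\bF)$ into $\bF[U]$ and two-step complexes shows that the annihilator of $I_\bF$ is
\begin{equation}\label{eq:annihilator}
I_\bF^\perp=\pi\big(\ker (e\colon \HF_0^-(-Y;\bF)\to \bF)\big).
\end{equation}
Using dual generators to define $e$, we also have $\langle \pi(\xi),\pi(x)\rangle=e(\xi)e(x)$. Indeed, the $\bF[U]$-valued pairing of two degree zero classes is a constant, and may be evaluated at $U=0$ or at $U=1$.

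Let $J\subset \HFh_0(Y;\bF_p)$ consist of the reductions of those $\Z_{(p)}$-classes whose rational image lies in $I_\Q$. Define $J'\subset \HFh_0(-Y;\bF_p)$ in the same way, using $I_\Q^\perp$. We claim that $J'=J^\perp$. To see this, decompose $\widehat{\CF}(Y;\Z_{(p)})$, up to homotopy, into a summand with zero differential and two-step complexes $\d x=p^ny$ with $n\ge1$. On the first summand, $I_\Q$ and $I_\Q^\perp$ cut out a direct summand and its annihilator, and this relation survives reduction mod $p$. A two-step complex contributes $y$, but not $x$, to $J$. Its dual contributes $x^*$, but not $y^*$, to $J'$. The claim follows.

Now pick $\xi\in \HF^-_0(-Y;\bF_p)$ with $e(\xi)=1$. By \eqref{eq:no-unit}, $\pi(\xi)$ annihilates $I_{\bF_p}\cap J$, so it lies in $I_{\bF_p}^\perp+J'$. By \eqref{eq:annihilator} over $\bF_p$, we may change $\xi$ by an element of $\ker e$ so that $\pi(\xi)\in J'$. By \eqref{eq:annihilator} over $\Q$, the class $\xi$ is then matched with a rational class in $\ker e$.
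\end{proof}

\begin{prop}\label{prop:pure}
The quotient $\Th/\Theta_p$ is torsion-free.
\end{prop}
\begin{proof}
Suppose that $nY\in \Theta_p$, with $n\ge 1$. Both $d_{\bF_p}$ and $d_\Q$ are non-negative on $\pm nY$, so they vanish on $Y$. If $(1,0)$ were in $\Pi_p(-Y)$, then it would be in $\Pi_p(-nY)$, contradicting \eqref{eq:rank-one}. By Lemma~\ref{lem:dichotomy}, $\Pi_p(Y)$ contains a unit. The same argument applies to $-Y$.
\end{proof}

\section{Twisting and weighted basepoints}\label{sec:twisting}

In this section, we state our lattice model, and prove the uniform estimates on which it rests.

\subsection{Twist families}\label{sec:families}

Let $L=L_1\cup L_2\cup L_3\cup L_4\subset S^3$ be an oriented link with vanishing linking numbers, and with framings
\[
(\varepsilon_1,\varepsilon_2,\varepsilon_3,\varepsilon_4)=(1,1,-1,-1).
\]
Let $\Delta_i$ be finitely many disjoint embedded disks, transverse to $L$ and with boundaries disjoint from $L$, and let $n_i$ be integers. Define linear forms on $\R^4$ by $\ell_i(t)=\sum_j (\Delta_i\cdot L_j)t_j$. We call these data a \emph{twist family} if each $\ell_i$ is non-zero and
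\begin{equation}\label{eq:balanced}
\sum_i n_i\,\ell_i(t)^2=0\qquad\text{for all }t.
\end{equation}

Let $L(N)$ be obtained from $L$ by inserting $Nn_i$ right-handed full twists in the strands through $\Delta_i$, for each $i$. By \eqref{eq:balanced}, the twisting does not change the linking matrix. Hence surgery on $L(N)$ with framings $\varepsilon_j$ is a homology sphere, which we denote by $Y_N$.

Let $B$ be the function of period one with $B(x)=x(1-x)$ for $x\in[0,1]$. We set
\[
G(t)=\sum_i n_iB(\ell_i(t))\qquad\text{and}\qquad \Lambda(t)=\sum_{j=1}^4\varepsilon_jt_j(t_j+1).
\]
The function $G$ is $\Z^4$-periodic and vanishes on $\Z^4$. It is piecewise linear, by \eqref{eq:balanced}.

We refer to $\R^2=\R^2\times 0\subset \R^4$ as \emph{the plane}, and write $\Z^2$ for its lattice points. A \emph{branched plane} is a 2-dimensional polyhedron $P\subset \R^4$, invariant under $\Z^2$, which coincides with the plane near $\Z^2$, and also outside of the balls of radius $1/4$ about $\Z^2$. A \emph{cycle of degree $u$} on $P$ is a $\Z^2$-invariant, locally finite simplicial 2-cycle in $P$, which has multiplicity $1$ near $\Z^2$, and multiplicity $u$ outside of these balls.

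\begin{thm}\label{thm:lattice}
Fix a twist family and a branched plane $P$ such that $G>0$ on $P\setminus \Z^2$. The following holds for all sufficiently large $N$. If $p$ is a prime, and $P$ carries cycles of degree $u'$ over $\bF_p$ and of degree $u''$ over $\Q$, then $(u',u'')\in \Pi_p(Y_N)$.
\end{thm}

The proof occupies this section and the next.

\subsection{Heegaard diagrams}\label{sec:diagrams}

In each $\Delta_i$, pick a tree containing $\Delta_i\cap L$. To the union of $L$ and these trees, add arcs whose interiors miss the disks, until a regular neighborhood $H$ of the resulting graph is one side of a Heegaard splitting of $S^3$ of genus $g\ge 4$. Put $\Sigma=\d H$. We replace $\Delta_i$ by the properly embedded disk $\Delta_i\cap H$, and write $\eta_i\subset \Sigma$ for its boundary. Intersection with $\Delta_i$ extends $\ell_i$ to $H_1(H)$. Since $\ell_i\neq 0$, the disk $\Delta_i$ is non-separating.

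The handlebody $H$ is a boundary connected sum of $g$ solid tori, of which the first four are neighborhoods of the $L_j$. Let $\bs$ and $\gs$ consist of their meridians and longitudes. We take $\gamma_1,\dots,\gamma_4$ to be the framing curves, and choose the other longitudes so that the linking matrix of $\gs$ is non-singular. We identify $\R^4$ with the span of the $[L_j]$ in $H_1(H;\R)$.

For $j\le 4$, fix a thin annular neighborhood $A_j=[-1,1]\times \R/\Z$ of $\gamma_j$, with coordinates $(r,\varphi)$, so that $\gamma_j=\{r=0\}$ and $\bs\cap A_j=\{\varphi=0\}$. Since $\Sigma\setminus(\bs\cup\gs)$ is connected, it contains an open disk $D$ which meets each $A_j$ in the strip $\{r>0,\ |\varphi-1/2|<1/4\}$. Let $\as_0$ be attaching curves for the complement of $H$. We isotope $\as_0$ and the $\eta_i$ off $D$.

Suppose that $(\Sigma,\as,\bs)$ represents $S^3$. The linking matrix of the framed link $\gs$ in this 3-sphere is a quadratic form $Q_{\as}$ on $H_1(H)$. We say that $\as$ is \emph{allowed} if moreover $\as$ misses $D$ and $Q_{\as}$ is non-degenerate.

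Let $\tau_i$ be a Dehn twist along $\eta_i$. It extends over $H$ as a twist along $\Delta_i$. We choose its direction so that replacing $\as$ by $\tau_i\as$ inserts a right-handed twist in the link. Then
\begin{equation}\label{eq:Q-twist}
Q_{\tau_i^n\as}=Q_{\as}+n\ell_i^2.
\end{equation}
Let $\as_N$ be obtained from $\as_0$ by applying the maps $\tau_i^{Nn_i}$ one after another. At each stage, the determinant of $Q$ is a polynomial in $N$ which is non-zero at $N=0$. Hence all stages are allowed once $N$ is large, and we assume this from now on. The form $Q_{\as_N}$ restricts to $\sum\varepsilon_jt_j^2$ on $\R^4$. We arrange that $\as_N$ meets each $A_j$ in segments on which $\varphi$ is a non-zero constant.

\subsection{Comparing weighted systems}

A \emph{system} is a set of attaching curves $\bs'$ for $H$, which may pass through $D$. A \emph{weighted system} is a pair $(\bs',\nu)$, where $\nu$ is a weight supported in $D\setminus \bs'$.

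Fix a reference point in $D\setminus \bs'$. For $z\in D\setminus\bs'$, let $v(z)\in H_1(H)$ be the class which has the same intersection numbers with the compressing disks of $\bs'$ as a path in $D$ from the reference point to $z$. The following do not depend on the reference point:
\begin{align*}
\hol(\bs',\nu)&=\int v\,d\nu\in H_1(H;\R/\Z),\\
\Var_{\as}(\bs',\nu)&=\int Q_{\as}(v)\,d\nu-Q_{\as}\Big(\int v\,d\nu\Big).
\end{align*}
We call the first the \emph{holonomy}. The \emph{spread} of $\nu$ is $s(\nu)=1-\max_z\nu(z)$. We normalize $\Upsilon$ by setting
\[
\Uh(\as,\bs',\nu)=\Upsilon(\as,\bs',\nu)+\Var_{\as}(\bs',\nu).
\]

We say that two weighted systems are \emph{$\epsilon$-close} if, for every allowed $\as$, their values of $\Uh$ differ by at most $\epsilon$, and so do their depths. Isotopies and handleslides which miss the support of $\nu$ preserve the classes $v(z')-v(z)$. By Lemma~\ref{lem:basic}, they produce $0$-close weighted systems. So do ambient isotopies supported in $D$, applied to both $\bs'$ and $\nu$.

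Given a system $\bs'$, fix $\theta\in \bT_{\beta'}\cap\bT_\gamma$. For $z,z'\in D\setminus\bs'$, put
\[
\cost(z,z')=|\gr_z(\theta)-\gr_{z'}(\theta)|+2\min_a\#(a\cap \bs'),
\]
where $a$ ranges over arcs in $D$ from $z$ to $z'$. The cost is zero if some such arc misses $\bs'$.

\begin{lem}\label{lem:transport}
Suppose that $\int v\,d\nu=\int v\,d\nu'$ in $H_1(H;\R)$, and that $\nu'-\nu=\sum_l w_l(\delta_{z_l'}-\delta_{z_l})$ with $w_l\ge 0$. Then $(\bs',\nu)$ and $(\bs',\nu')$ are $\epsilon$-close, for $\epsilon=2\sum_l w_l\cost(z_l,z_l')$.
\end{lem}
\begin{proof}
Let $\as$ be allowed, and let $\xs\in \bT_\alpha\cap \bT_{\beta'}$. The triple $(\as,\bs',\gs)$ describes the trace of surgery on $\gs$, which has intersection form $Q_{\as}$ and no first homology. Hence there is a class $\psi\in \pi_2(\xs,\theta,\ys)$ for some $\ys$. We examine how \eqref{eq:grading} depends on $z\in D$.

The term $\gr_z(\ys)$ is constant, since $D$ misses $\as\cup\gs$. The triply periodic domain with $\gs$-boundary $\gamma_j$ has $\bs'$-boundary determined by the linking numbers of $\gamma_j$, so its multiplicity at $z$ is $\pm Q_{\as}(\gamma_j,v(z))$ plus a constant. By \eqref{eq:chern}, $c_1(\frs_z(\psi))$ is a constant plus $\pm2$ times the Poincar\'e dual of $v(z)$. Thus $c_1(\frs_z(\psi))^2/4$ differs from $Q_{\as}(v(z))$ by an affine function of $v(z)$.

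Finally, the $\bs'$-boundary of $\psi$ is a linear combination of the curves in $\bs'$, plus one embedded arc in each curve. Hence $n_{z'}(\psi)-n_z(\psi)$ is a linear function of $v(z')-v(z)$, up to an error of at most $\#(a\cap\bs')$.

Altogether, there is a linear function $\lambda_{\xs}$ such that
\[
\gr_z(\xs)+Q_{\as}(v(z))+\lambda_{\xs}(v(z))
\]
changes by at most $\cost(z,z')$ when $z$ is replaced by $z'$. We integrate this expression against $\nu'-\nu$. Since the means of $v$ agree, we find that $\gr_\nu(\xs)+\Var_{\as}(\bs',\nu)$ changes by at most $\epsilon/2$. Now apply Lemma~\ref{lem:basic}.
\end{proof}

To compare two different systems, we merge them into one. We write $\bs'\sim_S\bs''$ if two systems are related by isotopies and handleslides which miss $S$.

\begin{lem}\label{lem:merge}
Let $\bs^1$ and $\bs^2$ be systems, and let $S_1\subset D\setminus \bs^1$ and $S_2\subset D\setminus \bs^2$ be disjoint finite sets.
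\begin{enumerate}
\item There is a system $\bs^*$ with $\bs^*\sim_{S_1}\bs^1$ and $\bs^*\sim_{S_2}\bs^2$. If an arc $a$ from a point of $S_1$ to a point of $S_2$ misses $\bs^1\cup \bs^2$, then $\bs^*$ may be chosen to miss $a$.
\item Given such a $\bs^*$ and a class $w\in H_1(H)$, there is another system with the same two equivalences, for which $v(z_2)-v(z_1)$ is changed by $w$ for all $z_1\in S_1$ and $z_2\in S_2$.
\end{enumerate}
\end{lem}
\begin{proof}
Two systems which miss a disk are related by isotopies and handleslides in the complement of that disk \cite[Proposition~7.1]{OSDisks}. We apply this to a neighborhood of $a$, and work in its complement. The handleslides may be performed first, along thin regions which miss $S_2$. Hence we may assume that $\bs^2=f_1(\bs^1)$ for an ambient isotopy $f_s$ starting at the identity.

Perturb the motion $f_s^{-1}(S_2)$ so that it avoids $S_1$, and extend it to an ambient isotopy $g_s^{-1}$ which fixes $S_1$. Put $\bs^*=g_1(\bs^1)$. Clearly $\bs^*\sim_{S_1}\bs^1$. The two motions of $S_2$ are homotopic, so by isotopy extension $\bs^*$ is isotopic to $f_1(\bs^1)$ in the complement of $S_2$.

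For the second claim, pick a disk which contains $S_2$ and misses $\bs^*\cup S_1$. Push it around a loop in $\Sigma\setminus S_1$, dragging $\bs^*$ along. This is an isotopy in the complement of $S_1$. The old and new systems both miss the disk, so they are also related by moves which miss $S_2$. The classes $v(z_2)-v(z_1)$ all change by the class of the loop, up to an overall sign.
\end{proof}

\begin{lem}\label{lem:compare}
Fix systems $\bs^1,\bs^2$ and finite sets $S_1\subset D\setminus\bs^1$, $S_2\subset D\setminus\bs^2$. There is a constant $C$ with the following property. If $\nu_1$ and $\nu_2$ are weights on $S_1$ and $S_2$ with $\hol(\bs^1,\nu_1)=\hol(\bs^2,\nu_2)$, then $(\bs^1,\nu_1)$ and $(\bs^2,\nu_2)$ are $C(s(\nu_1)+s(\nu_2))$-close.
\end{lem}
\begin{proof}
Write $s=s(\nu_1)+s(\nu_2)$, and let $z_1$ and $z_2$ be points of largest mass. Move $(\bs^2,S_2)$ by an isotopy supported in $D$, so that $S_1$ and $S_2$ are disjoint, and $z_1$ and $z_2$ are joined by a short arc missing $\bs^1\cup\bs^2$. Let $\bs^*$ be given by the first part of Lemma~\ref{lem:merge}.

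On $\bs^*$, the means of $v$ for $\nu_1$ and $\nu_2$ differ by an integral class $w$. Since $v(z_1)=v(z_2)$, we have $|w|\le C's$ for a constant $C'$. If $w=0$, we apply Lemma~\ref{lem:transport}, moving mass $\nu_1(z)\nu_2(z')$ from $z$ to $z'$. The pair $(z_1,z_2)$ has cost zero, and the other pairs carry total mass at most $s$, so the claim follows.

If $w\ne 0$, then $s$ is bounded away from zero, and any constant bound suffices. In this case we cancel $w$ using the second part of Lemma~\ref{lem:merge}, and then apply Lemma~\ref{lem:transport}. There are finitely many possibilities for $(z_1,z_2,w)$, so the constant can be chosen uniformly.
\end{proof}

\subsection{The effect of twisting}

\begin{prop}\label{prop:twist}
Fix a system $\bs'$ and a finite set $S\subset D\setminus \bs'$. There is a constant $C$, independent of $N$, such that for every weight $\nu$ on $S$, with holonomy $t$,
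\begin{align*}
\Big|\Uh(\as_N,\bs',\nu)-N\sum_in_iB(\ell_i(t))\Big|&\le Cs(\nu),\\
\dep(\as_N,\bs',\nu)&\le Cs(\nu).
\end{align*}
\end{prop}
\begin{proof}
For $\as_0$, both $|\Uh|$ and $\dep$ are at most $Cs(\nu)$. This follows from Lemma~\ref{lem:basic}, by comparing $\nu$ with a point mass. It therefore suffices to treat one disk $\Delta=\Delta_i$, and we drop the subscript. We show that if $\as$ and $\tau^n\as$ are allowed, then passing from one to the other changes $\Uh$ by $nB(\ell(t))$ and preserves the depth, up to errors of at most $Cs(\nu)$. Here $C$ will not depend on $\as$ or $n$.

The idea is to realize the holonomy $t$ on a system which misses $\eta$. Complete $\eta$ to a system $\eta,\beta_2'',\dots,\beta''_g$, and let $e_1,\dots,e_g$ be the dual basis of $H_1(H)$. Write $t=\sum t_je_j$ with $|t_j|\le 1/2$, so that $\ell(t)=t_1$. Let $\beta_1''$ be a push-off of $\eta$, and pick a reference point outside of the annulus between the two curves. A point of the annulus, reached by crossing $\beta_1''$, has $v=\pm e_1$. We choose the side of the push-off so that this sign is the sign of $t_1$.

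For $j\ge 2$, an arc which spirals around a curve dual to $\beta_j''$, first in one direction and then in the other, reaches points with $v=\pm ge_j$. These arcs and the arc into the annulus can be chosen to form an embedded tree in the connected surface $\Sigma\setminus\eta$. By an isotopy of $\Sigma\setminus \eta$, which we also apply to $\bs''$, we move the tree into $D$. Apart from the choice of a side, this construction does not depend on $\nu$.

Let $\nu''$ have mass $|t_1|$ at the point in the annulus, mass $|t_j|/g$ at the point with $v=\operatorname{sign}(t_j)ge_j$, and the remaining mass at the reference point. Its holonomy is $t$, and $s(\nu'')\le \sum|t_j|\le Cs(\nu)$. By Lemma~\ref{lem:compare}, we may replace $(\bs',\nu)$ by $(\bs'',\nu'')$.

The twist $\tau$ fixes $\bs''$ and $D$, so $\Upsilon$ and $\dep$ are now the same for $\as$ and for $\tau^n\as$. By \eqref{eq:Q-twist}, $\Var$ changes by $n$ times the variance of $\ell(v)$ with respect to $\nu''$. This variance is $|t_1|(1-|t_1|)=B(\ell(t))$.
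\end{proof}

\section{From lattice cycles to Floer cycles}\label{sec:cycles}

In this section, we prove Theorem~\ref{thm:lattice}. We wind the curves $\beta_j$ along the $\gamma_j$, so that a single diagram carries weights for all $t$ in a large box.

\subsection{A non-vanishing lemma}\label{sec:winding}

Consider a standard triple $(\Sigma,\as,\bs,\bs')$ for $+1$ surgery on a knot in a homology sphere. One curve $\gamma\in\bs'$ meets one curve $\beta\in \bs$ in a single point, and the other curves of $\bs'$ are small translates of those of $\bs$. Let $A=[-1,1]\times \R/\Z$ be a neighborhood of $\gamma$, with coordinates $(r,\varphi)$ as in Section~\ref{sec:diagrams}.

For an integer $k>0$, let $f\colon[-1,1]\to \R$ be the piecewise linear function with
\[
f(-1)=0,\quad f(-\tfrac13)=-k,\quad f(\tfrac13)=k,\quad f(\tfrac23)=-k,\quad f(1)=0.
\]
To \emph{wind $\beta$ by $k$} is to replace $\beta\cap A$ by the smoothed graph $\varphi=f(r)$. In the universal cover of $A$, the part of the graph over $[-\frac13,\frac13]$ cuts out triangles with $\gamma$ and the segments of $\as$. We choose the direction of $\varphi$ so that these are positive domains for $(\as,\bs,\bs')$.

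Let $z^+$, $z^-$ and $w$ be the points on the segment $\varphi=1/2$ with $r=\frac13$, $\frac23$ and $-\frac13$. Fix a weight $\nu_0$ supported outside of $A$ and of the thin regions between translates, and put
\[
\nu_\pm=\tfrac14\delta_{z^\pm}+\tfrac34\nu_0.
\]
Fix a $\Spin^c$ equivalence class of triangles, and let $\Phi\colon C(\as,\bs)\to C(\as,\bs')$ be the corresponding triangle map for the wound diagram. Write $c(z)$ for the value of $c_1(\frs_z)$ on a generator of the second homology of the cobordism. Set $h_z=\gr_z+c(z)^2/4$ and $h_\nu=\int h_z\,d\nu$.

\begin{lem}\label{lem:wall}
The following holds for all sufficiently large $k$. Suppose that $x_+$ and $x_-$ are generating cycles in $C(\as,\bs)$ with $h_{\nu_\pm}(x_\pm)\ge k^2/100$, and that $\d x=x_+-x_-$. Then $\Phi(x_\pm)=0$, and $\Phi(x)$ is a generating cycle in $C(\as,\bs')$.
\end{lem}
\begin{proof}
In this proof, $O(1)$ denotes a quantity bounded independently of $k$ and of the generator under consideration. We first compute gradings, and then use them to decompose the complex.

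To each generator $\xs$ we assign a class $\psi_{\xs}\in \pi_2(\xs,\theta,\ys)$. Suppose that the $\beta$-coordinate of $\xs$ lies in $A$, at $r=r_{\xs}$, and put $f(\xs)=f(r_{\xs})$. Let $\ys$ be obtained by sliding this coordinate along $\as$ to $\gamma$, and moving the other coordinates to the nearest intersection points. The domain of $\psi_{\xs}$ consists of $g-1$ small triangles, together with the signed region between the graph of $f$ and the line $\varphi=f(\xs)$, for $r$ between $0$ and $r_{\xs}$.

The remaining generators do not depend on $k$. For each of them, we pick a class in the unwound diagram whose $\beta$-boundary has multiplicity zero on $A\cap\{r<0\}$, and carry it along under the winding. Such a class exists, because we may add multiples of the triply periodic domain. For these generators we put $r_{\xs}=1$ and $f(\xs)=0$.

In all cases $\mu(\psi_{\xs})=O(1)$, since $f$ has only four monotone pieces. For $z$ on the segment $\varphi=1/2$, write $f(z)=f(r_z)$. For $z$ in the support of $\nu_0$, put $f(z)=0$. If $z$ lies on the segment with $r_z$ between $0$ and $r_{\xs}$, then
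\begin{equation}\label{eq:mult}
n_z(\psi_{\xs})=\operatorname{sign}(r_{\xs})\,(f(\xs)-f(z))+O(1).
\end{equation}
For the other points $z$ just mentioned, $n_z(\psi_{\xs})=O(1)$.

Let $\cP$ be a triply periodic domain which generates the second homology. It has coefficient $\pm1$ along $\beta$. Choosing its sign suitably, its multiplicity is $-f(r)+O(1)$ on $A$, and $O(1)$ elsewhere. We compute $\sigma(\psi_{\xs},\cP)$ using a point near the vertex $\xs$. The arcs to the two adjacent edges are short, and the arc to the third edge runs along $\as$ and meets $\bs'$ a bounded number of times. Hence $\sigma(\psi_{\xs},\cP)=-f(\xs)+O(1)$. Equation~\eqref{eq:chern} now gives $c(z)=2f(z)+O(1)$, and
\[
\langle c_1(\frs_z(\psi_{\xs})),[\cP]\rangle=c(z)-2m,\qquad m=m(\xs)=f(\xs)+O(1).
\]
The integer $m$ does not depend on $z$. It vanishes exactly when $\psi_{\xs}$ is in our fixed equivalence class. The diagram $(\as,\bs')$ does not depend on $k$, so \eqref{eq:grading} yields
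\begin{equation}\label{eq:height}
h_z(\xs)=m(c(z)-m)-2n_z(\psi_{\xs})+O(1).
\end{equation}

Put $m_+=m+1$ if $r_{\xs}>\frac13$, and $m_+=m$ otherwise. Put $m_-=m-1$ if $r_{\xs}<-\frac13$, and $m_-=m$ otherwise. Substituting \eqref{eq:mult} into \eqref{eq:height}, we obtain
\begin{align*}
h_{z^+}(\xs)&=m_+(c(z^+)-m_+)+O(1),& c(z^+)&=2k+O(1),\\
h_{w}(\xs)&=m_-(c(w)-m_-)+O(1),& c(w)&=-2k+O(1).
\end{align*}
We have $|m_\pm|\le k+O(1)$ and $m_+-m_-\in\{0,1\}$. Hence the generators are partitioned into three sets:
\begin{enumerate}
\item Those with $m_+\ge 1$, which have $h_{z^+}\ge k-O(1)$ and $h_w\le O(1)$.
\item Those with $m_-\le -1$, which have $h_w\ge k-O(1)$ and $h_{z^+}\le O(1)$.
\item Those with $m_+=m_-=0$, for which $h_{z^+}$ and $h_w$ are $O(1)$.
\end{enumerate}
Write $K_+$, $K_-$ and $K_0$ for their spans. The differential lowers each $h_z$ by at most one, so $K_+$ and $K_-$ are subcomplexes when $k$ is large. If $\ys$ appears in $\Phi(\xs)$, then $\gr_z(\ys)\ge h_z(\xs)-5/4$ by \eqref{eq:grading}. Therefore $\Phi$ vanishes on $K_+\oplus K_-$.

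Next, we show that $\Phi$ is an isomorphism on $K_0$, following \cite[Section~4]{OSKnots}. The generators of $K_0$ are those with $|r_{\xs}|<\frac13$ and $m=0$. Moving along this part of $\beta$ by one turn changes $m$ by one. Hence $\xs\mapsto \ys$ is a bijection from the generators of $K_0$ to $\bT_\alpha\cap\bT_{\beta'}$. The class $\psi_{\xs}$ contributes $\pm\ys$ to $\Phi(\xs)$, by the Riemann mapping theorem.

Any other class contributing to $\Phi(\xs)$ has domain $\psi_{\xs}+\phi$, up to thin periodic domains, where $\phi\in \pi_2(\ys,\ys')$ has index zero. We have $\phi\neq 0$, since adding a non-zero thin periodic domain to $\psi_{\xs}$ creates a negative multiplicity. Each region of $(\as,\bs')$ has a point outside of the thin regions and of the support of $\psi_{\xs}$, so $\phi\ge 0$. Such classes $\phi$ cannot form a closed loop, as their sum would be a positive multiple of $[\Sigma]$ with index zero. Thus $\Phi|_{K_0}$ is triangular with diagonal entries $\pm1$.

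We now have a short exact sequence of complexes
\[
0\longrightarrow K_+\oplus K_-\longrightarrow C(\as,\bs)\overset{\Phi}{\longrightarrow}C(\as,\bs')\longrightarrow 0.
\]
By \eqref{eq:height}, $h_{\nu_\pm}(\xs)=m(\pm k/2-m)+O(k)$. Hence each generator appearing in $x_\pm$ has $\pm m\ge 1$, and so $x_\pm\in K_\pm$. In particular, $\Phi(x)$ is a cycle. The connecting homomorphism, followed by projection to $H_*(K_+)$ and the map to $H_*(C(\as,\bs))=\Z$, takes $[\Phi(x)]$ to the generator $[x_+]$. It follows that $[\Phi(x)]$ generates $H_*(C(\as,\bs'))=\Z$.
\end{proof}

\subsection{A family of weights}\label{sec:family}

We return to the setting of Theorem~\ref{thm:lattice}. For $j\le 4$, wind $\beta_j$ by $k_j$ in $A_j$, and call the resulting system $\bs^{\mathrm{w}}$. We take $k_3=k_4=4$. The numbers $k_1$ and $k_2$ will be chosen after $N$, and no constant in this subsection depends on $N$, $k_1$ or $k_2$. Put
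\[
R_j=k_j/4,\qquad I_j=[-R_j,R_j],\qquad X=I_1\times I_2\times I_3\times I_4.
\]

Fix a reference point $z_0\in D$ outside of the annuli. For each integer $|l|\le k_j$, let $z_{j,l}\in A_j$ be the point with $\varphi=1/2$, $r\in[\frac13,\frac23]$ and $f(r)\in \Z$, such that $v(z_{j,l})=l[L_j]$. Extend $l\mapsto \delta_{z_{j,l}}$ to a path of weights $\mu_j$ by linear interpolation. For $t\in X$, put
\[
\nu^0_t=\frac14\sum_{j=1}^4\mu_j(4t_j).
\]
Then $\int v\,d\nu^0_t=t$.

\begin{lem}\label{lem:linear-error}
There is a constant $C_1$ such that $|\Uh(\as_N,\bs^{\mathrm{w}},\nu_t^0)-NG(t)|$ and $\dep(\as_N,\bs^{\mathrm{w}},\nu_t^0)$ are at most $C_1(1+|t|)$ for all $t\in X$.
\end{lem}
\begin{proof}
In each $A_j$, fix two nearby points with $\varphi=1/2$ and $r>0$, and let $S$ be the resulting set of eight points. Let $\bs^0$ be obtained by replacing each $\beta_j\cap A_j$ by a graph, so that the two points have $v=0$ and $v=[L_j]$. Let $T_j(r,\varphi)=(r,\varphi\pm\chi(r))$, where $\chi$ is supported in $(0,1)$ and equals $1$ near the two points. We choose the sign so that applying $T_j$ to $\bs^0$ adds $[L_j]$ to their classes. The $T_j$ commute, are isotopic to the identity, and equal the identity near $S\cup\gs$. For $q\in \Z^4$, write $T^q=\prod T_j^{q_j}$.

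The weight $\nu_t^0$ is supported on points $z_{j,q_j}$ and $z_{j,q_j+1}$, with $|q_j-4t_j|\le 1$. Slide these points radially to $S$, and straighten the graphs by linear interpolation. This shows that $(\bs^{\mathrm{w}},\nu_t^0)$ is $0$-close to $(T^q\bs^0,\nu)$, where $\nu$ is a weight on $S$ which gives mass $1/4$ to each pair.

We claim that $(T^q\bs^0,\nu)$ and $(T^qT_j^4\bs^0,\nu)$ are $C$-close, with $C$ independent of $q$ and $\nu$. Let $(S',\nu')$ be a small displacement of $(S,\nu)$ along short arcs. Since the $j$-th pair has mass $1/4$, the weighted systems $(\bs^0,\nu)$ and $(T_j^4\bs^0,\nu')$ have the same holonomy. By Lemma~\ref{lem:merge}, we may merge them into a system $\bs^*$ on which the two means of $v$ agree. Finitely many systems $\bs^*$ suffice for all $\nu$.

The system $T^q\bs^*$ merges $(T^q\bs^0,\nu)$ and $(T^qT_j^4\bs^0,\nu')$. Since $T^q$ is the identity near $\gs$ and near the short arcs, it changes neither the intersections with these arcs nor the gradings of $\theta$. Hence the means still agree, and the costs of the short arcs are bounded independently of $q$. The claim follows from Lemma~\ref{lem:transport}.

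Applying the claim at most $C'(1+|t|)$ times, we reduce to the case that $q\in\{0,1,2,3\}^4$. This case is covered by Proposition~\ref{prop:twist}.
\end{proof}

We now remove the error at finitely many lattice points. The last two coordinates are bounded on $P$, so there is an $R_0$ such that
\begin{equation}\label{eq:R0}
\Lambda(t)-3C_1(1+|t|)\ge 2\qquad\text{for all } t\in P\text{ with }|t|\ge R_0.
\end{equation}
Let $\cV$ be the set of points of $\Z^2$ of norm at most $R_0+1$. We assume that $R_1,R_2>R_0+2$.

Pick a tree $\Gamma\subset D$ which joins $z_0$ to the four segments $\varphi=1/2$. For each $u\in \cV$, pick a point $z_u\in D$ outside of $\Gamma$ and the annuli. The complement of $\gs\cup \Gamma\cup A_1\cup\dots\cup A_4$ is connected, and contains curves parallel to $\gamma_1$ and $\gamma_2$. We push the points $z_u$ around loops in this complement, dragging $\bs^{\mathrm{w}}$ along, so that afterwards $v(z_u)=u$. Call the resulting system $\bs^{(0)}$. The isotopy misses the support of $\nu^0_t$, so Lemma~\ref{lem:linear-error} holds for $\bs^{(0)}$ with the same constant.

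Define $\nu_t=\nu_t^0$, except on the cubes $|t-u|_\infty\le 1/4$ with $u\in \cV$. On these cubes, we set
\[
\nu_{u+sy}=(1-s)\delta_{z_u}+s\,\nu^0_{u+y},\qquad s\in[0,1],\quad |y|_\infty=1/4.
\]
We still have $\int v\,d\nu_t=t$, and now $s(\nu_t)\le 4|t-u|$ on the cubes. After sliding and straightening as in the proof of Lemma~\ref{lem:linear-error}, the weighted systems over the cubes use a finite list of systems and supports, independent of $k_1$ and $k_2$. By Proposition~\ref{prop:twist}, the errors there are at most $C_2|t-u|$.

To summarize, there is a continuous function $E\ge 0$, independent of $N$, $k_1$ and $k_2$, such that
\begin{equation}\label{eq:estimate}
|\Uh(\as_N,\bs^{(0)},\nu_t)-NG(t)|\le E(t),\qquad \dep(\as_N,\bs^{(0)},\nu_t)\le E(t).
\end{equation}
We may choose $E$ to be at most $C_3|t-u|$ on the cubes $|t-u|_\infty\le 1/3$ with $u\in \cV$, and to equal $C_1(1+|t|)$ elsewhere.

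\subsection{Proof of Theorem~\ref{thm:lattice}}

Put $F=NG+\Lambda$. Pick $0<r_0<1/8$ so that $P$ coincides with the plane within distance $2r_0$ of $\Z^2$. Since $G$ is piecewise linear and periodic, there is a $c>0$ such that $G(t)\ge c\dist(t,\Z^2)$ on $P$. Also, $\Lambda\ge 0$ on $\Z^2$. Together with \eqref{eq:R0} and the bounds on $E$, this shows that for large $N$,
\begin{equation}\label{eq:positivity}
F(t)-3E(t)\ge
\begin{cases}
0&\text{for all }t\in P,\\
2&\text{for }t\in P\text{ with }\dist(t,\cV)\ge r_0.
\end{cases}
\end{equation}
We fix such an $N$.

\subsubsection*{The triangle maps}

For $1\le i\le 4$, let $\bs^{(i)}$ be obtained from $\bs^{(i-1)}$ by replacing the $i$-th curve by $\gamma_i$, and the other curves by small translates. The diagram $(\as_N,\bs^{(i)})$ represents surgery on the first $i$ components of $L(N)$, and does not depend on $k_1,\dots,k_i$. Write $C^{(i)}=C(\as_N,\bs^{(i)})$.

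Since the linking numbers of $L(N)$ vanish, Equation~\eqref{eq:chern} allows us to pick an equivalence class of triangles in the $i$-th triple with $c(z)=\pm(1+2v_i(z))$, for all $z$ in the supports of the $\nu_t$. Here $v_i(z)$ is the $i$-th coordinate of $v(z)\in \Z^4$, computed for $\bs^{(0)}$. Let $\Phi_i\colon C^{(i-1)}\to C^{(i)}$ be the triangle map. On the generators of $C^{(i)}$, define
\[
h^{(i)}_t=\gr_{\nu_t}+\int\sum_{j>i}\varepsilon_jv_j(v_j+1)\,d\nu_t.
\]
By \eqref{eq:grading}, the maps $\Phi_1$ and $\Phi_2$ lower this quantity by at most one, while $\Phi_3$ and $\Phi_4$ do not lower it. The last two maps are isomorphisms on homology, by \eqref{F3}. Since $D$ misses $\as_N\cup\gs$, the points $z_{j,l}$ with $j\le i$ lie in the same region of $(\as_N,\bs^{(i)})$ as $z_0$.

We have $h^{(4)}_t=\gr_{z_0}$. To check this at a point $z_u$, note that the loops used in Section~\ref{sec:family} may be taken to miss $\beta_5,\dots,\beta_g$, and we choose them in this way. Then $D$ lies in a single region of $(\as_N,\bs^{(4)})$. At the other extreme,
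\[
h^{(0)}_t=\gr_{\nu_t}+\Var_{\as_N}(\bs^{(0)},\nu_t)+\Lambda(t).
\]

\subsubsection*{A chain map from the 2-skeleton}

By \eqref{eq:estimate}, for each $t\in X$ there is a generating cycle in $C^{(0)}$ with $h^{(0)}_t\ge F(t)-E(t)$. Furthermore, each boundary $y$ has a primitive with $h_t^{(0)}\ge h_t^{(0)}(y)+1-E(t)$.

Triangulate $X$ so that $P\cap X$, $I_1\times I_2$ and $I_1\times 0$ are subcomplexes. (We omit the last two coordinates when they are zero.) To each vertex, assign a generating cycle as above, always in the same homology class. To each edge, assign a primitive of the difference of the cycles at its ends. The boundary of a 2-simplex then gives a cycle of odd parity, which is a boundary, and we assign a primitive to the 2-simplex.

This defines a chain map $\Psi_0$ from the simplicial chains of the 2-skeleton to $C^{(0)}$. The functions $F$, $E$ and $h^{(0)}_t(\xs)$ are continuous in $t$. Hence, if the triangulation is fine enough,
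\begin{equation}\label{eq:simplex}
h_t^{(0)}(\Psi_0(\sigma))\ge F(t)-3E(t)+\dim\sigma-\tfrac12\qquad\text{for all }t\in \sigma.
\end{equation}
Put $\Psi_i=\Phi_i\circ\dots\circ\Phi_1\circ \Psi_0$.

\subsubsection*{The plane maps to a generator}

We now choose $k_2$ large, and then choose $k_1$ large depending on $k_2$. For $i=1,2$, we require that $F-3E-3\ge R_i^2/2=k_i^2/32$ on the faces $|t_i|=R_i$ of $X$. The values of $h_t^{(i)}$ on generators are bounded independently of $t$ and of $k_1,\dots,k_i$, and we require that $R_i^2/2$ exceed this bound. By \eqref{eq:simplex}, $\Psi_i$ then vanishes on the faces $|t_i|=R_i$.

We also require $k_i$ to be large enough for Lemma~\ref{lem:wall} to apply to $\Phi_i$. For $i=1$, we use the weights $\nu_t$ at the two points $t=(\pm R_1,0)$. For $i=2$, we use those with $t\in I_1\times\{\pm R_2\}$. In the second case the points $z_{1,l}$ may be replaced by $z_0$. Thus in both cases the weights have the form $\nu_\pm$, with $\nu_0$ independent of $k_1,\dots,k_i$. The function $h_{\nu_\pm}$ of the lemma differs from $h_t^{(i-1)}$ by $1/4$.

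Applying the lemma to $x=\Psi_0(I_1\times 0)$ shows that $\Psi_1(I_1\times 0)$ is a generating cycle, and that $\Phi_1$ is zero on homology. The cycles $\Psi_1(I_1\times\{\pm R_2\})$ are homologous to $\Psi_1(I_1\times0)$, and their difference is $\pm\d \Psi_1(I_1\times I_2)$. Applying the lemma again, we see that $\Psi_2(I_1\times I_2)$ is a generating cycle. Hence so is $\Psi_4(I_1\times I_2)$. We use its class to define the map $e$ for $Y_N$.

\subsubsection*{The matched classes}

Let $Z$ be a cycle of degree $u$ on $P$, over $\bF_p$ or $\Q$, restricted to $X$. Its boundary lies in the faces $|t_1|=R_1$ and $|t_2|=R_2$. Modulo these faces, it differs from $u\,(I_1\times I_2)$ by a 2-cycle in $X$. The map $\Psi_4$ vanishes on the faces. It takes 2-cycles to boundaries, since $\Phi_1$ is zero on homology. Therefore $\Psi_4(Z)$ is a cycle which represents $u$ times the generator.

If $\sigma$ is a 2-simplex of $P$, then \eqref{eq:simplex} gives
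\[
\gr_{z_0}(\Psi_4(\sigma))\ge F(t)-3E(t)-\tfrac12\qquad\text{for all }t\in\sigma.
\]
Gradings are integers. By \eqref{eq:positivity}, the left side is non-negative, and it is positive unless $\sigma$ lies within distance $r_0$ of $\cV$. Thus $\Psi_4(Z)$ defines a class in $\HF_0^-(Y_N)$ on which $e$ takes the value $u$.

Let $Z_0$ be the sum of the oriented 2-simplices of the plane which lie within distance $r_0$ of $\cV$. The cycle $Z$ has multiplicity one on these simplices. Hence the image of $\Psi_4(Z)$ in $\widehat{\CF}_0(Y_N)$ is the grading zero part of the integral chain $\Psi_4(Z_0)$, which does not depend on $Z$. This chain is a cycle over $\Q$, and hence over $\Z$. The classes obtained from the two given cycles on $P$ are therefore matched, and $(u',u'')\in \Pi_p(Y_N)$. \qed

\section{Completing the proof of Theorem~\ref{thm:main}}

In this section, we construct the manifolds $Y_p$. We identify $\R^4$ with $\bC^2$ by writing $t=(t_1+it_3,t_2+it_4)$, and we let $\bT=\R^4/\Z^4$. Multiplication by $i$ acts on $\bT$.

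\subsection{Separating cycles}

\begin{lem}\label{lem:pontryagin}
Let $D_1=\mathbb{D}\times 0$ and $D_2=0\times \mathbb{D}$ be the coordinate disks in the unit bidisk. There are 2-chains in the bidisk, one over $\Z[1/p]$ with boundary $\d D_1$, and one over $\bF_p$ with boundary $\d D_2$, whose supports are disjoint.
\end{lem}
\begin{proof}
For small $\epsilon>0$, consider the disk
\[
S=\{(z,w): w^p=\epsilon(z-\tfrac14),\ |z|\le \tfrac12\}.
\]
Its boundary covers the circle $|z|=1/2$ with degree $p$. In the region $1/2\le |z|\le 3/4$, attach to $S$ the mapping cylinder of this covering, ending on the circle $\{|z|=3/4,\ w=0\}$. The first chain is $1/p$ times the result, plus the part of $D_1$ with $|z|\ge 3/4$.

The disk $D_2$ meets this chain in $p$ points, all of which are positive transverse intersections with $S$. Remove small disks around these points from $D_2$. Join the first of the resulting circles to each of the other $p-1$, using thin tubes which follow arcs in $S$. The chain obtained in this way misses the first one. Its boundary is $\d D_2$ minus $p$ times the first circle.
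\end{proof}

\begin{lem}\label{lem:plane}
For each prime $p$, there is a branched plane $P$ which carries a cycle of degree $1$ over $\bF_p$ and a cycle of degree $-1$ over $\Z[1/p]$, and whose image $\overline P\subset\bT$ satisfies $\overline P\cap i\overline P=\{0\}$.
\end{lem}
\begin{proof}
We work in $\bT$. Let $M_1$ be the image of the plane. Pick a smooth, non-increasing function $\vartheta\colon[0,\infty)\to[0,\pi]$, equal to $\pi$ near $0$ and to $0$ on $[1/5,\infty)$, which has $\pi/2$ as a regular value. Let $M_2$ be obtained from $M_1$ by replacing the disk of radius $1/5$ about $0$ by the image of
\[
x=(x_1,x_2)\mapsto (e^{i\vartheta(|x|)}x_1,x_2).
\]
Orient $M_2$ so that it agrees with $M_1$ near $0$. It then has the opposite orientation outside of the disk.

The displayed map preserves norms, and each plane $e^{i\vartheta}\R\times \R$ is totally real. Hence
\[
M_1\cap iM_1=M_2\cap iM_2=\{0\}.
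\]
Apart from $0$, the surfaces $M_1$ and $iM_2$ meet in two points $\pm y$, given by $x_2=0$ and $\vartheta(|x|)=\pi/2$. These intersections are transverse.

Apply Lemma~\ref{lem:pontryagin} in a very small ball about $y$, and symmetrically about $-y$. This turns $M_1$ into a cycle over $\bF_p$ with support $P_1$, and turns $iM_2$ into a cycle over $\Z[1/p]$ with support $iP_2$, where $P_1\cap iP_2=\{0\}$. Both supports are invariant under $-1$, so also $P_2\cap iP_1=\{0\}$. Since the balls are small, we still have $P_1\cap iP_1=P_2\cap iP_2=\{0\}$. We take $\overline P$ to be a close piecewise linear approximation of $P_1\cup P_2$, which is unchanged near $0$ and outside of the ball of radius $1/4$.
\end{proof}

\subsection{Realizing a weight function}

Write $\|x\|$ for the distance from $x\in\R$ to $\Z$. Let $\mathcal{T}$ be the rational span of the functions $\|\ell(t)\|$, where $\ell$ ranges over non-zero integral linear forms. We have
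\[
2\|\ell\|=4B(\ell)-B(2\ell)\qquad\text{and}\qquad 4\ell^2-(2\ell)^2=0.
\]
Hence each element of $\mathcal{T}$ has a positive multiple of the form $\sum n_lB(\ell_l)$, with integers $n_l$ satisfying \eqref{eq:balanced}.

\begin{lem}\label{lem:function}
Let $P$ be as in Lemma~\ref{lem:plane}. There is a $G\in \mathcal{T}$ such that $G(it)=-G(t)$, and $G>0$ on $\overline P\setminus\{0\}$.
\end{lem}
\begin{proof}
The Fourier series of $\|x\|$ and M\"obius inversion give the uniformly convergent expansions
\[
\|x\|=\frac2{\pi^2}\sum_{n\text{ odd}}\frac{1-\cos 2\pi nx}{n^2},\qquad 1-\cos 2\pi x=\frac{\pi^2}2\sum_{n\text{ odd}}\frac{\mu(n)\|nx\|}{n^2}.
\]
Hence $\mathcal{T}$ is uniformly dense in the space of even continuous functions on $\bT$ which vanish at $0$.

Let $K=\overline P\cup-\overline P$, so that $K\cap iK=\{0\}$. The function
\[
G_0(t)=\dist(t,iK)-\dist(t,K)
\]
changes sign under $i$, and is positive on $\overline P\setminus\{0\}$. Let $M_1\subset \bT$ be the image of the plane. The closure of $\overline P\setminus M_1$ misses $0$, so there is a rational $\delta>0$ such that $G_0>33\delta$ on it. Pick $G_1\in \mathcal{T}$ within $\delta$ of $G_0$. Replacing $G_1(t)$ by $(G_1(t)-G_1(it))/2$, we may assume that $G_1$ changes sign under $i$. Since $G_1$ is Lipschitz, there is a constant $C$ such that
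\[
G_1(t)\ge -\min\big(C\max(\|t_1\|,\|t_2\|),\ \delta\big)\qquad\text{for }t\in \overline P\cap M_1.
\]

It remains to correct $G_1$ near the origin. For a positive integer $m$, put $\omega(x)=\frac2m\sum_{n=1}^{2m}\|nx\|$. Summing the inequality $\|nx\|+\|(n+l)x\|\ge \|lx\|$ over $n\le m$ shows that $\omega(x)\ge \|lx\|$ for all $1\le l\le m$. Therefore
\[
\min(m\|x\|,\tfrac14)\le \omega(x)\le 2.
\]
Choose $m$ with $8\delta m>C$, and set
\[
G(t)=G_1(t)+8\delta\big(\omega(t_1)+\omega(t_2)-\omega(t_3)-\omega(t_4)\big).
\]
On $M_1$ we have $t_3=t_4=0$, so the two bounds above show that $G>0$ on $(\overline P\cap M_1)\setminus\{0\}$. On the rest of $\overline P$, we have $G\ge G_0-33\delta>0$.
\end{proof}

\subsection{The manifolds $Y_p$}

\begin{proof}[Proof of Theorem~\ref{thm:kappa}]
The first part was proven in Section~\ref{sec:kappa}. For the second, fix an odd prime $p$, and let $P$ and $G$ be given by Lemmas~\ref{lem:plane} and~\ref{lem:function}. After rescaling $G$, we may write $G/4=\sum n_lB(\ell_l)$, with integers $n_l$ satisfying \eqref{eq:balanced}.

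Consider the orientation reversing diffeomorphism
\[
\rho(x,y,z)=(-y,x,-z)
\]
of $S^3=\R^3\cup\{\infty\}$, which has order four. Let $L_1$ and $L_2$ be oriented unit circles in the $xz$-plane, centered at $(0,0,3)$ and $(0,0,6)$. Let $L_3=\rho(L_1)$ and $L_4=\rho(L_2)$. The map $\rho^2$ reverses each component, so $\rho$ acts on $H_1(L;\R)=\bC^2$ as multiplication by $i$.

For each $l$, pick a disk $\Delta_l$ whose intersection numbers with $L$ are given by $\ell_l$. We take these disks to be thin strips along generic arcs which cross $L$ the required number of times. Then the disks $\rho^s(\Delta_l)$, for $s=0,1,2,3$, are pairwise disjoint. Give $\rho^s(\Delta_l)$ the coefficient $(-1)^sn_l$. This is a twist family, and its periodic function is
\[
\frac14\sum_{s=0}^3(-1)^sG(i^{-s}t)=G(t).
\]

The map $\rho$ takes right-handed twists to left-handed twists, so it preserves $L(N)$. It exchanges the components of framing $+1$ with those of framing $-1$. Hence it induces an orientation reversing diffeomorphism of $Y_N$. In particular $2Y_N=0$ in $\Th$, and $Y_N\in \Theta_q$ for every prime $q$.

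We define $Y_p$ to be the member $Y_N$ of this family, for an $N$ given by Theorem~\ref{thm:lattice}. The two cycles of Lemma~\ref{lem:plane} show that $(1,-1)\in \Pi_p(Y_p)$, so $\kappa_p(Y_p)=-1$. If $q\ne p$, the cycle over $\Z[1/p]$ gives cycles of degree $-1$ over both $\bF_q$ and $\Q$. Hence $(-1,-1)\in \Pi_q(Y_p)$, and $\kappa_q(Y_p)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $V\subset \Th$ be generated by the $Y_p$ with $p\equiv 3\pmod 4$. Then $2V=0$. Let $Y$ be the sum of a non-empty finite set of these generators, and let $Y_p$ be one of its terms, so that $\kappa_p(Y)=-1$.

Suppose that $Y=2Y'$ in $\Th$. Then $Y'\in \Theta_p$ by Proposition~\ref{prop:pure}, and $\kappa_p(Y')^2=-1$. This is impossible when $p\equiv3\pmod 4$.

It follows that $V\cong(\Z/2)^\infty$, and that $V$ injects into the $\bF_2$-vector space $\Th/2\Th$. A linear left inverse of this injection gives a retraction of $\Th$ onto $V$.
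\end{proof}

\begin{rem}\label{rem:definite}
Suppose that $Y\in \Theta_p$ bounds a negative definite 4-manifold $W$, possibly with $b_2(W)=0$. After surgery on loops, we may assume that $b_1(W)=0$. By a theorem of Elkies \cite{Elkies}, there is a $\Spin^c$ structure on $W$ with $c_1^2+b_2(W)\ge 0$. By \eqref{F3}, some class in $\HF^-_0(Y;\Z)$ maps to a generator of $\HF^\infty_0(Y;\Z)$. Hence $(1,1)\in\Pi_p(Y)$, and $\kappa_p(Y)=1$. The positive definite case follows by reversing orientations. Thus no non-zero element of $V$ bounds a definite 4-manifold. In particular, $V$ injects into the rational homology cobordism group.
\end{rem}

\end{document}
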